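# The optimal arithmetic condition for analytic linearization on tori of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yoccoz proved that Brjuno's condition is necessary and sufficient for the analytic linearization of circle diffeomorphisms close to a rotation. We find the necessary and sufficient condition in every dimension, for torus maps, torus flows and Kolmogorov's theorem. It asks for a nested sequence of convex sets, and it reduces to Brjuno's condition when these sets are balls. We also show that Brjuno's condition is not necessary for the linearization of holomorphic germs in dimension at least two.

## 1. Introduction

Let $d\ge2$, $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and $\mathbb T_\Delta=\{\theta\in\mathbb C^d/2\pi\mathbb Z^d:|\operatorname{Im}\theta|<\Delta\}$. Let $\omega\in\mathbb R^d$ have rationally independent coordinates, and put
$$w(k)=\log\frac1{|k\cdot\omega|},\qquad k\in\mathbb Z^d\setminus\{0\}.$$

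We say that **KAM$(\omega,\Delta)$** holds if the following is true. Every real-analytic vector field that is close enough to $\omega$ on $\mathbb T_\Delta$, and has an orbit with rotation vector $\omega$, is the image of $\omega$ under a diffeomorphism that extends to a holomorphic map $\mathbb T_{\Delta/2}\to\mathbb T_\Delta$. The same definition applies to diffeomorphisms of $\mathbb T^{d-1}$ near the translation by $2\pi\alpha$, where $\alpha\in[0,1)^{d-1}$ and $\omega=(1,\alpha)$.

### Previous results

Arnold and Moser [A, M] treated Diophantine $\omega$. By the work of Brjuno and Rüssmann [Br, R1] (see also [P, C+]), it suffices that
$$\sum_j2^{-j}\max_{0<|k|\le2^j}w(k)<\infty.\tag{1.1}$$
For circle maps ($d=2$), Yoccoz [Y1, Y2] proved that (1.1) is optimal. Risler [Ri] showed that under (1.1) the linearizable complex perturbations form an analytic submanifold. Goncharuk and Yampolsky [GY] identified this submanifold as a stable manifold of renormalization.

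For $d\ge3$, Argentieri and Corsi [AC] found a sufficient condition for torus maps that takes the directions of the resonances into account. They also gave a non-Brjuno vector satisfying it. No matching converse was known, and the optimal condition is stated as an open problem in [AC] and [C+]. For germs in several variables it was open whether Brjuno's condition is necessary [Re, §3.4]; a negative answer is anticipated in [AC].

### New results

Write $h_K(k)=\sup_{x\in K}k\cdot x$, and let $B_R\subset\mathbb R^d$ be the closed ball of radius $R$ about $0$.

**Definition.** Let $\mathfrak b(\omega)\in[0,\infty]$ be the infimum of those $R$ for which there are $n_0$ and nonempty compact convex sets $B_R\supset K_{n_0}\supset K_{n_0+1}\supset\cdots$ such that
$$h_{K_n}(k)-h_{K_{n+1}}(k)\ge1\quad\text{whenever }n\ge n_0\text{ and }0<|k\cdot\omega|\le e^{-n}.\tag{1.2}$$

**Theorem A.** There is $C=C(d)$ with the following properties.

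(a) If $\Delta>C\mathfrak b(\omega)$, then KAM$(\omega,\Delta)$ holds. Moreover, consider the complex vector fields near $\omega$ in the sup norm on $\mathbb T_\Delta$. Those having a forward orbit in $\mathbb T_{\Delta/2}$ with rotation vector $\omega$ form a complex submanifold of codimension $d$. Each of them is conjugate to $\omega$ by a holomorphic embedding $\mathbb T_{\Delta/2}\to\mathbb T_\Delta$.

(b) If $\Delta<\mathfrak b(\omega)/C$, then KAM$(\omega,\Delta)$ fails. There are real-analytic fields, arbitrarily close to $\omega$ on $\mathbb T_\Delta$, that are $C^\infty$-conjugate to $\omega$ and have rotation vector $\omega$, but for which no conjugacy extends to a holomorphic map $\mathbb T_{\Delta/2}\to\mathbb T_\Delta$.

(c) If $\mathfrak b(\omega)=\infty$, then for every $\Delta$ these fields can be chosen so that no conjugacy is real-analytic.

The same statements hold for diffeomorphisms of $\mathbb T^{d-1}$, with codimension $d-1$ in (a).

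In particular, **KAM$(\omega,\Delta)$ holds for every $\Delta$ if and only if $\mathfrak b(\omega)=0$, and for some $\Delta$ if and only if $\mathfrak b(\omega)<\infty$.**

To compare with (1.1), let $Q_n=\min\{|k|:w(k)\ge n\}$. Exchanging the order of summation shows that (1.1) is equivalent to $\sum1/Q_n<\infty$. This says that the $K_n$ can be concentric balls, and then $\mathfrak b=0$. If $d=2$, the vectors in (1.2) lie within $O(e^{-n})$ of the line $\omega^\perp$, so $\mathfrak b<\infty$ forces $\sum1/Q_n<\infty$. Thus the case $d=2$ is the theorem of Yoccoz and Risler.

**Theorem B.** Let $h(I)$ be real-analytic near $0\in\mathbb R^d$, with $\nabla h(0)=\omega$ and invertible Hessian, and let $r>0$ be small. If $\Delta>C\mathfrak b(\omega)$, every real-analytic Hamiltonian close enough to $h$ on $\mathbb T_\Delta\times\{I\in\mathbb C^d:|I|<r\}$ has an invariant analytic Lagrangian graph with rotation vector $\omega$. The flow on it is linearized by a holomorphic map $\mathbb T_{\Delta/2}\to\mathbb T_\Delta$.

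For $h=\omega\cdot I+|I|^2/2$ this is false when $\Delta<\mathfrak b(\omega)/C$. When $\mathfrak b(\omega)=\infty$, it is false even if the linearization is only required to be real-analytic.

**Theorem C.** If $\alpha\in[0,1)^m$ and $\mathfrak b(1,\alpha)<\infty$, every holomorphic germ of $(\mathbb C^m,0)$ with linear part $\operatorname{diag}(e^{2\pi i\alpha_j})$ is linearizable. For each $m\ge2$ there is $\alpha$ with $\mathfrak b(1,\alpha)=0$ that violates both (1.1) and Brjuno's condition for germs.

We do not know whether values $0<\mathfrak b<\infty$ occur, and we claim no converse for germs.

### Method

Sufficiency (§2) combines three known ideas: the slowly converging iteration of [R2, P], Koch's damping of resonant modes [K], and the direction-dependent loss of domain of [AC].

The main work is the converse (§§3–6). Like Yoccoz's construction, it runs renormalization backwards. His one-dimensional surgery is replaced by a $\bar\partial$ argument (§5), which handles arbitrarily many resonances of the same scale at once. Our models have conjugacies with positive coefficients, as in Davie's work [D].

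We use the following theorem repeatedly.

**Hörmander's theorem** [H, Theorem 2.2.3]. Let $\Omega\subset\mathbb C^d$ be bounded, open and pseudoconvex, and let $\phi$ be plurisubharmonic (psh) on $\Omega$. Every $\bar\partial$-closed $(0,1)$-form $\beta\in L^2(e^{-\phi})$ equals $\bar\partial y$ for some $y$ with $\int|y|^2e^{-\phi}\le e(\operatorname{diam}\Omega)^2\int|\beta|^2e^{-\phi}$.

## 2. Sufficiency

We treat two cases together. Either $m=d$, or $m=d-1$ and $\omega=(1,\alpha)$, in which case $\theta_1$ is time. Identify $\mathbb R^m$ with the span of the last $m$ coordinate vectors, and let $U$ be its closed unit ball.

If $\Delta>C\mathfrak b(\omega)$, we may assume that the sets in (1.2) satisfy $0\in K_n\subset(\Delta/60)U$. To see this when $m=d-1$, first apply the projection $x\mapsto x-x_1\omega$. It changes the support values in (1.2) by $O(e^{-n})$, which we compensate by doubling the sets. In both cases we then translate.

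Let $I\in\mathbb C^m$ be the actions conjugate to the last $m$ angles. When $m=d-1$, the expression $\omega\cdot I$ also includes the action conjugate to time, on which nothing else depends. For $K\subset\mathbb R^m$ and $F=\sum F_{k,a}e^{ik\cdot\theta}I^a$, set
$$\|F\|_{K,r}=\sum|F_{k,a}|\,e^{h_K(k)}r^{|a|-1}.$$
The norm $r\|\cdot\|_{K,r}$ is submultiplicative, and it dominates the supremum on $\{-\operatorname{Im}\theta\in K,\ |I_j|\le r\}$. If $K\supset K'+\sigma U$, Cauchy estimates on $j$ equally spaced intermediate domains give the usual bound for iterated Poisson brackets:
$$\|\operatorname{ad}_G^jF\|_{K',r/2}\le\big(C_d\,j\,\|G\|_{K,r}/\sigma\big)^j\|F\|_{K,r},\qquad j\geq 1.\tag{2.1}$$

**Proposition 2.1.** Let $\Delta>C\mathfrak b(\omega)$, and let $\varepsilon$ be small in terms of $\omega$ and $\Delta$. If $\|F\|_{0.9\Delta U,r}<\varepsilon$, there is $\lambda(F)\in\mathbb C^m$, holomorphic in $F$, such that $\omega\cdot I+\lambda(F)\cdot I+F$ has an invariant Lagrangian torus $\theta\mapsto(\theta+u(\theta),v(\theta))$ carrying the linear flow $\omega$. This map extends holomorphically to $\operatorname{Im}\theta\in0.6\Delta U$, and $\lambda,u,v/r=O(\varepsilon)$. Everything is real if $F$ is real, and $v=0$ if $F$ is linear in $I$.

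*Proof.* Put $\varepsilon_n=4^{-n}\varepsilon$, $r_n=16^{-n}r$, $\sigma_n=\Delta/(20(n+1)^2)$, and
$$\tilde K_n=6K_{n_0+n}+\Big(0.7\Delta+\sum_{j\ge n}\sigma_j\Big)U\subset0.9\Delta U.$$
Write $\|\cdot\|_n=\|\cdot\|_{\tilde K_n,r_n}$. At step $n$ we have a family $\omega\cdot I+\lambda\cdot I+F_n(\lambda)$, holomorphic in $|\lambda|_1<10\varepsilon_n$, with $\|F_n\|_n\le\varepsilon_n$. Drop the constant term and write
$$F_n=\mu(\lambda)\cdot I+F^{\rm nr}+F^{\rm res}+F^{\ge2}.$$
Here $F^{\ge2}$ contains the terms with $|a|\ge2$. The remaining terms with $k\ne0$ go into $F^{\rm res}$ if $w(k)\ge n_0+n$, and into $F^{\rm nr}$ otherwise.

Choose $G_n$ with $\operatorname{ad}_{G_n}(\omega\cdot I)=-F^{\rm nr}$ and $\|G_n\|_n\le e^{n_0+n}\varepsilon_n$. Its time-one map transforms the Hamiltonian into
$$\omega\cdot I+(\lambda+\mu(\lambda))\cdot I+F^{\rm res}+F^{\ge2}+Q.$$
By (1.2), the choice of $r_n$, and (2.1), respectively,
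$$\|F^{\rm res}\|_{n+1}\le16e^{-6}\varepsilon_n\le\frac{\varepsilon_n}{16},\qquad\|F^{\ge2}\|_{n+1}\le\frac{\varepsilon_n}{16},\qquad\|Q\|_{n+1}\le\frac{C_d\,e^{n_0+n}\varepsilon_n^2}{\sigma_n}\le\frac{\varepsilon_n}8.$$
The last inequality holds for all $n$ when $\varepsilon$ is small, because $e<4$.

Since $|\mu|_1\le\varepsilon_n$, the map $\lambda\mapsto\lambda+\mu(\lambda)$ has a holomorphic inverse on the ball of radius $10\varepsilon_{n+1}$, with Lipschitz constant at most $6/5$. Reparametrizing by it completes the step. The compositions of these inverses converge uniformly to a single value $\lambda(F)$.

Finally, $\sum\|G_n\|_n/\sigma_n^2=O(\varepsilon)$. Hence the composed time-one maps have bounded derivatives in the variables $(\theta,I/r_n)$, and they converge on $I=0$. In these variables the $n$-th Hamiltonian field on $I=0$ tends to $(\omega,0)$. The limit is the required torus. ∎

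**Proof of Theorem A(a).** For $X=\omega+f$ take $F=f(\theta)\cdot I$. We obtain $\Phi$ close to the identity with $\Phi^*X=\omega-(D\Phi)^{-1}\lambda(f)$. Averaging along an orbit shows that $X$ has a forward orbit in $\mathbb T_{\Delta/2}$ with rotation vector $\omega$ exactly when $\lambda(f)=0$. For constant $f$ we have $\lambda(f)=-f$, so $\lambda$ is a submersion near $0$.

For a map $\theta\mapsto\theta+2\pi\alpha+g(\theta)$, use the isotopy $\theta+t\alpha+\chi(t)g(\theta)$. Here $\chi$ is smooth, equals $0$ near $t=0$, and equals $1$ near $t=2\pi$. The generating field is smooth and periodic in $t$, and holomorphic in $\theta$ and $g$. Apply the same argument with $m=d-1$. ∎

**First part of Theorem B.** Write $H(\theta,\xi+I)=h(\xi)+\nabla h(\xi)\cdot I+F_\xi$. On an action radius $r'$ we have $\|F_\xi\|=O(r'+\sup|H-h|/r')$, which can be made arbitrarily small. Brouwer's theorem gives a small real $\xi$ with $\nabla h(\xi)=\omega+\lambda(F_\xi)$. ∎

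**First part of Theorem C.** Fix $\Delta>C\mathfrak b$. After rescaling, the germ is $A\circ(\mathrm{id}+g)$, where $A$ is the linear part and $g=O(|z|^2)$ is as small as we wish on the polydisc of radius $2e^\Delta$. Suspend it by the isotopy $\operatorname{diag}(e^{it\alpha_j})\circ(\mathrm{id}+\chi(t)g)$, and put $z_j=e^{i\theta_{j+1}}$.

The time-periodic fields given by power series in $z$ of order at least two have zero mean in the angle coordinates. They are preserved by all operations in the proof of Proposition 2.1. Thus $\lambda=0$, and the Lie series give a conjugacy whose restriction to $|z_j|=1$ has a Fourier series of the form $z+O(|z|^2)$. It extends to the unit polydisc, where it linearizes the germ by the maximum principle. ∎

## 3. Selecting sparse clusters of resonances

Put $T(L)=e^L+\max_{0<|k|\le L}|k\cdot\omega|^{-1}$, and let $T^j$ be its $j$-th iterate.

A *system* is a sequence $\Gamma=(\Gamma_n)$ of finite sets of integer vectors with $w>0$. Its *width* $\mathfrak w(\Gamma)$ is the infimum of those $R$ for which there are nested nonempty compact convex sets $K_n\subset B_R$ such that, for all large $n$,
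$$h_{K_{n-1}}(k)-h_{K_n}(k)\ge w(k)\qquad(k\in\Gamma_n).\tag{3.1}$$
Minkowski sums show that width is subadditive under termwise unions. Deleting empty terms, or finitely many terms, does not change it.

**Lemma 3.1.** Given $j\in\mathbb N$ and $\vartheta>0$, there is $c=c(d,j,\vartheta)>0$ with the following property. If $\mathfrak b(\omega)>0$, there are a unit vector $\nu\perp\omega$ and a system of nonempty sets $\Gamma_n$ such that, with $\ell_n=\min_{\Gamma_n}|k|$ and $L_n=\max_{\Gamma_n}|k|$:

1. all its vectors satisfy $w(k)\ge|k|^{1/2}$ and $\big|k/|k|-\nu\big|\le\vartheta$, and all the numbers $k\cdot\omega$ have the same sign;
2. $L_n\le\exp(\ell_n^{1/4})$ and $\ell_{n+1}\ge T^j(L_n)$;
3. $\mathfrak w(\Gamma)\ge c\,\mathfrak b(\omega)$.

If $\mathfrak b(\omega)=\infty$, we can also require that $k/|k|\to\nu$ as $n\to\infty$, uniformly in $k\in\Gamma_n$.

*Proof.* If $w(k)/|k|$ is unbounded, take singletons along a sparse sequence with $w(k)/|k|\to\infty$, convergent directions and constant sign. This system has infinite width.

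Now assume $w(k)\le\beta|k|$ for all $k$. Take $M_0$ large, let $M_{i+1}=\exp(M_i^{1/4})$, and set
$$\Sigma_i=\{k:M_i\le|k|<M_{i+1},\ w(k)\ge|k|^{1/2}\}.$$

*The values of $w$ on $\Sigma_i$ lie in at most $d$ intervals of the form $[W,2W)$.* Otherwise there are $k_0,\dots,k_d\in\Sigma_i$ with $w(k_{l+1})\ge2w(k_l)$. By Cramer's rule they satisfy a nontrivial integer relation with coefficients at most $M_{i+1}^d$ in absolute value. Let $k_l$ be the first vector occurring in it. Taking the product with $\omega$ gives $e^{-w(k_l)}\le dM_{i+1}^de^{-2w(k_l)}$. Hence $M_i^{1/2}\le\log d+dM_i^{1/4}$, which is false.

*We have $\mathfrak b(\omega)\le4d\,\mathfrak w(\Sigma)$.* Let $K_i$ satisfy (3.1) for $\Sigma$, and consider a pair $(n,k)$ with $n$ large and $w(k)\ge n$. If $|k|\ge n^2$, the balls of radii $\sum_{l\ge n}l^{-2}$ satisfy (1.2) for this pair. Otherwise, for some $i$,
$$k\in\Sigma_i\quad\text{and}\quad n\in J_i:=[M_i^{1/2},\beta M_{i+1}].$$
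The intervals $J_i$ with $i$ even are disjoint. For $n\in J_i$ let
$$a_n=1/\min\{w(k):k\in\Sigma_i,\ w(k)\ge n\},$$
with $a_n=0$ if the set is empty. The indices with $1/a_n\in[W,2W)$ satisfy $n<2W$, so they contribute at most $2$ to $\sum a_n$. Thus $\sum_{J_i}a_n\le2d$.

For even $i$ and $n\in J_i$, define
$$K'_n=(2d-\tau_n)K_{i-1}+\tau_nK_i,\qquad\tau_n=\sum_{l\in J_i,\ l<n}a_l.$$
Between $J_i$ and $J_{i+2}$ let $K'_n=2dK_i$. These sets are nested. For the pairs in question, their support function drops by at least $a_nw(k)\ge1$. Do the same for odd $i$, and add the two sequences and the balls. This proves the inequality.

Now split $\Sigma$ according to $i$ modulo $2j+1$, the sign of $k\cdot\omega$, and a finite partition of the sphere into sets of diameter at most $\vartheta$. One piece has width at least $c\,\mathfrak b$. Property 2 holds because $T(M_i)\le M_{i+2}$. Take for $\nu$ an accumulation point of the directions in this piece.

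Suppose finally that this piece has infinite width. By compactness and subadditivity, we can choose $\nu$ so that the vectors with direction in any given neighbourhood of $\nu$ form a system of infinite width. Given $n_i$, keep only the directions within $\min(\vartheta,1/i)$ of $\nu$. By Blaschke's selection theorem, there is $n_{i+1}$ such that no nested sets in $B_i$ satisfy (3.1) for $n_i<n\le n_{i+1}$. Concatenating these finite ranges gives a system of infinite width with convergent directions. ∎

## 4. The model vector fields

### Conventions for §§4–6

We apply Lemma 3.1 with $j$ large and $\vartheta$ small, both depending only on $d$. Order the coordinates so that $|\omega_1|$ is maximal and $|\nu_d|=\max_{i\ge2}|\nu_i|$. Since $\nu\perp\omega$, we get $|\nu_d|\ge1/d$. Replacing $\Gamma$ by $-\Gamma$, and reversing time, if necessary, we may assume
$$\nu_d\ge1/d,\qquad k_d\ge|k|/(2d),\qquad k\cdot\omega>0\qquad(k\in\Gamma_n).$$
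Deleting initial terms, we make $\ell_1$ larger than all constants depending on $\omega$ and $\Delta$ that occur below. Put $\varepsilon_n=\exp(-\ell_n^{1/3})$.

A quantity at stage $n$ is **controlled** if it is at most $T^{j'}(L_n)$, where $j'$ depends only on $d$. Sums, products and exponentials of controlled quantities are controlled, and so are their images under $T$. In §§4–5, $C$ denotes a controlled quantity. Only finitely many exponents $j'$ will occur, and none depends on $j$. We take $j$ much larger than all of them. Then $\ell_{n+1}^{1/4}$ exceeds every controlled quantity of stage $n$.

Use the coordinates $z_l=e^{i\theta_l}$ on $(\mathbb C^*)^{d-1}\times\mathbb C$. Write $z=(z',z_d)$ and $x_l=\log|z_l|=-\operatorname{Im}\theta_l$, allowing $x_d=-\infty$. The field $\omega$ becomes $N=i\sum\omega_lz_l\partial_l$. Set
$$E=z_d\partial_d,\qquad\Phi_u(z)=(z',z_de^{u(z)}).$$
For holomorphic $u$, the map $\Phi_u$ carries $N+fE$ to $N+\tilde fE$ if and only if
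$$Nu+f\,(1+Eu)=\tilde f\circ\Phi_u.\tag{4.1}$$

All conjugacies will converge on the region
$$P=\{|x'|\le2\Delta,\ \nu\cdot x\le0\}.$$
For our vectors $k$, and $\vartheta$ small,
$$0\le h_P(k)/k_d=2\Delta\,|k'/k_d-\nu'/\nu_d|\le\Delta/4.\tag{4.2}$$
Let $P_n$ be the $\Delta/(n+1)$-neighbourhood of $P$ in the variable $x$.

With $\gamma=3+1/\Delta$, put
$$\rho_0=c_0\Big(\sum_{l<d}(|z_l|^\gamma+|z_l|^{-\gamma})+|z_d|^\gamma+|z_d|^2\Big).$$
Choose $c_0$ so that $\rho_0$ has maximum $1/2$ on the box $\{|x_l|\le10d\Delta\ (l<d),\ x_d\le10d\Delta\}$. This box contains $P_0$. There are constants $C_1,C_2$, depending only on $d$, such that:

- $\rho_0\le5$ implies $|x'|<C_1\Delta$ and $x_d<C_1\Delta$;
- $k\cdot x\le0$ for all our $k$ on the *low region* $\{|x'|\le C_1\Delta,\ x_d\le-C_2\Delta\}$.

### Inductive definition

Suppose $\rho_{n-1}$ is defined. Let $\Omega_{n-1}(t)=\{\rho_{n-1}<t\}$, and let $h_{n-1}(k)$ be the supremum of $k\cdot x$ on $\Omega_{n-1}(4)$. For $k\in\Gamma_n$ set
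$$c_k=\max\Big(h_{n-1}(k)-\tfrac12w(k),\ \ h_P(k)+\frac{2\Delta|k|}n\Big),\qquad p_n=i\sum_{k\in\Gamma_n}\frac{k\cdot\omega}{k_d}e^{-c_k}z^k.\tag{4.3}$$
On $\Omega_{n-1}(4)$ we have $|p_n|\le\sum e^{-w(k)/2}\le\varepsilon_n$.

The model field is $N+p_nE$. Its linearization $S_n=\Phi_{s_n}$, with $s_n=\sum_ms_{n,m}z^m$, is determined by $Ns_n=p_n\circ S_n$, that is,
$$\sum_m(m\cdot\omega)s_{n,m}z^m=\sum_{k\in\Gamma_n}\frac{k\cdot\omega}{k_d}e^{-c_k}z^ke^{k_ds_n}.\tag{4.4}$$
We solve this recursively in $m_d$, with $m$ in the semigroup generated by $\Gamma_n$. All these $m$ have $m\cdot\omega>0$, so **all the coefficients $s_{n,m}$ are nonnegative**. Define
$$\bar s_n=\sum s_{n,m}e^{m\cdot x}\in[0,\infty],\qquad\rho_n(z)=\rho_{n-1}\big(z',z_de^{\bar s_n(z)}\big),$$
with $\rho_n=\infty$ where $\bar s_n=\infty$.

By induction, $\rho_n-\rho_0$ is a series of exponentials $e^{m\cdot x}$ with nonnegative coefficients, where $m\in\mathbb R^d$ and $m_d\ge3$. Hence $\rho_n$ is convex in $x$ and increasing in $x_d$, and its Levi form dominates that of $\rho_0$. Also $\rho_n\ge\rho_{n-1}$, and
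$$\rho_{n-1}\circ S_n\le\rho_n,\quad\text{with equality at points with nonnegative coordinates.}\tag{4.5}$$

**Lemma 4.1.**

(a) If $\bar s_n<\infty$ at $x$, then $k\cdot x<c_k$ for all $k\in\Gamma_n$.

(b) We have $\bar s_n\le\varepsilon_n$ on $P_{n-1}$ and on the low region. Moreover $\rho_n\le1/2$ on $P_n$.

(c) On a Euclidean $1/C$-neighbourhood $\mathcal U_n$ of $\Omega_n(4)$, we have $\rho_n\le5$, and the $C^2$ norms of $\rho_n$, $\rho_{n-1}\circ S_n$ and $s_n$ are at most $C$. The map $S_n$ is injective there, and $|1+Es_n|\ge1/C$.

*Proof.* (a) Keep only one term on the right of (4.4). The solution is then $-k_d^{-1}\log(1-e^{-c_k}z^k)$, and $s_n$ dominates it coefficient by coefficient.

(b) Let $y(\tau)$ be any truncation of $\bar s_n$ in the degree $m_d$, evaluated at $x+\tau\omega$. By (4.4),
$$y'\le\sum_k(k\cdot\omega)\,e^{k\cdot x-c_k+\tau k\cdot\omega}\,e^{L_ny},\qquad y(-\infty)=0.\tag{4.6}$$
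On the two regions, $\sum_ke^{k\cdot x-c_k}\le\sum_ke^{-\Delta|k|/n}\le\exp(-\ell_n^{1/2})$. As long as $y\le1/L_n$ and $\tau\le0$, (4.6) gives $y\le3\exp(-\ell_n^{1/2})$. This is less than both $1/L_n$ and $\varepsilon_n$, so the bound persists up to $\tau=0$.

Consequently $z\mapsto(z',z_de^{\bar s_n})$ maps $P_n$ into $P_{n-1}$. The bound on $\rho_n$ follows by induction.

(c) On $\Omega_n(4)$ we have $x_d+\bar s_n<C_1\Delta$. Together with (b), this gives $\bar s_n\le C$ there. By (4.6), such a bound also holds at $x+\tau\omega$ for some $\tau\ge1/C$. If $|\xi|\le\tau\min_k(k\cdot\omega)/|k|$, then $m\cdot\xi\le\tau\,m\cdot\omega$ on the whole semigroup, so the bound holds at $x+\xi$. Using (b) near $z_d=0$, we get $\bar s_n\le C$ on a Euclidean $1/C$-neighbourhood of $\Omega_n(4)$.

On a smaller such neighbourhood, the derivatives of $s_n$ and $\bar s_n$ are bounded term by term. Shrinking it again, both $S_n$ and $z\mapsto(z',z_de^{\bar s_n})$ map it into $\mathcal U_{n-1}$. Hence $\rho_n\le5$ there. One more shrinking gives the $C^2$ bounds, again term by term.

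Along $z(\tau)=(e^{\tau\omega_l}z_l)_l$, $\tau\le0$, the curve $S_n(z(\tau))$ is an orbit of $-i(N+p_nE)$, and $s_n(z(\tau))\to0$ as $\tau\to-\infty$. If $S_n(z)=S_n(\tilde z)$, uniqueness of orbits gives $z_de^{s_n(z(\tau))}=\tilde z_de^{s_n(\tilde z(\tau))}$ for all $\tau\le0$. Thus $z=\tilde z$.

Finally, $N(1+Es_n)=((Ep_n)\circ S_n)(1+Es_n)$. Integrating along the same curve gives $|1+Es_n|\ge e^{-L_n\bar s_n}$. ∎

In particular, the sets $\Omega_n(t)$ with $1\le t\le4$ are bounded pseudoconvex Reinhardt domains.

## 5. Reversing one renormalization step

The next proposition is the main step of the converse. It realizes every small perturbation of $N$ on the smaller domain $\Omega_n$ by a small perturbation of the model on the larger domain $\Omega_{n-1}$. Put $t_n=3-2^{-n}$.

**Proposition 5.1.** There is a controlled $\Lambda_n$ with the following property. Let $f$ be holomorphic on $\Omega_n(t_n)$, with $\sup|f|\le\Lambda_n^{-2}$. Then there are holomorphic functions $\varphi$ on $\Omega_{n-1}(t_{n-1})$ and $v$ on $\Omega_n(2)$, bounded by $\Lambda_n\sup|f|$, such that $S_n\circ\Phi_v$ carries $N+fE$ on $\Omega_n(3/2)$ to $N+(p_n+\varphi)E$.

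In the proof we write $\rho=\rho_n$, $r=\rho_{n-1}$, $S=S_n$, $s=s_n$ and $\eta=(t_n-t_{n-1})/4$. We put
$$S^*\varphi=\frac{\varphi\circ S}{1+Es}.$$
By (4.1), $S$ carries $N+(S^*\varphi)E$ to $N+(p_n+\varphi)E$. Let $R^\tau$ be the real-time flow of $N$. It is a group of rotations.

Let $Z$ be the closure of the set of points of $\Omega_n(4)$ with positive coordinates. It meets every torus $\{|z_l|=\text{const}\}$ in $\Omega_n(4)$. The idea is to absorb singularities near $Z$ into $\varphi$, and to move all other singularities out of the domain along the flow.

Let $Z_b$ be the $b$-neighbourhood of $Z$. Let $\chi_b$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $Z_b$, supported in $Z_{2b}$, and with $|D^i\chi_b|\le C_db^{-i}$ for $i\le2$.

### Step 1. Making the boundaries coincide near $Z$

By (4.5), $F=\rho-r\circ S$ is nonnegative and vanishes on $Z$. Therefore $F\le C\operatorname{dist}(\cdot,Z)^2$ and $|DF|\le C\operatorname{dist}(\cdot,Z)$ near $Z$. We use a slowly varying cutoff, as in [CE, Ch. 3]:
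$$\chi=\frac1J\sum_{i=1}^J\chi_{2^{i+3}b}.$$
The derivatives of the summands are supported in essentially disjoint shells. So the Levi form of $r\circ S+\chi F$ differs by at most $C/J$ from a convex combination of the Levi forms of $r\circ S$ and $\rho$. Here $C$ does not depend on $J$ or $b$. Both of those forms are at least $1/C$.

Choose first $J$ and then $1/b$ controlled and large enough. Then $\chi$ has compact support in $\mathcal U_n$, $\chi=1$ on $Z_{16b}$, and $\chi F\le\eta/2$. The Levi form of $r\circ S+\chi F$ is at least $1/C$.

### Step 2. Making the flow transverse away from $Z$

There is a controlled $\tau_1$ such that every orbit in $\Omega_n(4)$ spends a proportion at least $1/C$ of the time $[0,\tau_1]$ in $Z_b$. To see this, consider $\prod_l\big(\frac{1+\cos\theta_l}2\big)^M$ on $\mathbb T^d$. Its Fourier coefficients are nonnegative with sum $1$, and its mean is at least $(2M+1)^{-d}$. For a controlled $M$, it is less than a quarter of its mean at distance greater than $b/C$ from $0$. Its time averages differ from its mean by at most $2T(dM)/\tau_1$. The claim follows.

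Define
$$a=\int_0^{\tau_1}\Big(1-\frac\tau{\tau_1}\Big)\chi_b\circ R^\tau\,d\tau\ge0.$$
Its derivative along the flow is $\dot a=\tau_1^{-1}\int_0^{\tau_1}\chi_b\circ R^\tau d\tau-\chi_b$. Thus $|\dot a|\le1$, and $\dot a\ge1/C$ on $\Omega_n(4)\setminus Z_{2b}$.

For $1/\kappa$ controlled and large enough, the following four functions are psh:
$$\tilde\rho=\rho+\kappa a,\qquad\rho^+=\tilde\rho-\kappa\chi_{3b},$$
$$\tilde r=r+(\chi F+\kappa\chi a)\circ S^{-1},\qquad r^+=\tilde r-\kappa\chi_{3b}\circ S^{-1}.$$
The compactly supported terms are extended by zero. We may also assume $0\le\tilde\rho-\rho\le\eta$ and $0\le\tilde r-r\le\eta$.

Let $D_t,D_t^+\subset\Omega_n(4)$ be the sets where $\tilde\rho<t$ and $\rho^+<t$. Let $V_t,V_t^+\subset\Omega_{n-1}(4)$ be the sets where $\tilde r<t$ and $r^+<t$. All four are pseudoconvex. We have $\tilde r\circ S\le\tilde\rho$, with equality on $Z_{16b}$. So for $2\le t\le3$,
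$$S(D_t)\subset V_t,\qquad S(D_t^+)\subset V_t^+,\qquad S^{-1}(V_t)\cap Z_{16b}=D_t\cap Z_{16b}.\tag{5.1}$$
Also $D_t^+\setminus D_t\subset Z_{6b}$ and $V_t^+\setminus V_t\subset S(Z_{6b})$. By Lemma 4.1(c), $S^*$ has controlled norm between the corresponding $L^2$ spaces.

### Step 3. The linear equation

**Lemma 5.2.** Let $2\le t\le3$, and let $g\in L^2(D_t)$ be holomorphic. There are holomorphic functions $u$ on $D_t$ and $\psi$ on $V_t$ such that, in the $L^2$ norms,
$$Nu+S^*\psi=g,\qquad\|u\|+\|Eu\|+\|\psi\|\le C\|g\|.$$

*Proof.* It suffices to solve the equation up to an error of norm at most $\|g\|/2$, and then iterate.

*(i) Extension across the boundary near $Z$.* By (5.1), the function $\psi_0=(\chi_{7b}(1+Es)g)\circ S^{-1}$, extended by zero, is smooth on $V_t$. The form $\bar\partial\psi_0$ vanishes on $V_t\cap S(Z_{7b})$. It therefore extends by zero to a closed form on $V_t^+$.

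Solve $\bar\partial y=\bar\partial\psi_0$ on $V_t^+$ by Hörmander's theorem, and put $\psi=\psi_0-y$. Then $\psi$ is holomorphic on $V_t$, and
$$g_1:=g-S^*\psi=(1-\chi_{7b})g+S^*y$$
extends holomorphically to $D_t^+$. The norms of $\psi$ and $g_1$ are at most $C\|g\|$.

*(ii) Transport along the flow.* Choose $\tau_0\in[1/C,1/2]$ so that $R^\tau$ moves points of $\Omega_n(4)$ by less than $b$ for $|\tau|\le\tau_0$. Write $z_\tau=R^{-\tau}z$ for $0\le\tau\le\tau_0$. Call $z$ *near* if this arc meets $Z_{2b}$, and *far* otherwise.

- If $z$ is near, the arc lies in $Z_{3b}$, and $\rho^+(z_\tau)\le\tilde\rho(z)-\kappa/2$.
- If $z$ is far, $\tilde\rho(z_\tau)$ decreases in $\tau$ at rate at least $1/C$.

Hence $u_1(z)=\int_0^{\tau_0}g_1(z_\tau)\,d\tau$ is holomorphic on $D_t$. Likewise $g_2=g_1\circ R^{-\tau_0}$ is holomorphic on $D_{t+\mu}$ for some $\mu\ge1/C$. Both have norm at most $C\|g\|$, and
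$$g_1=Nu_1+g_2.$$

We must also bound $Eu_1(z)=\int_0^{\tau_0}(Eg_1)(z_\tau)\,d\tau$. For near points of $D_t$, the arc stays at distance at least $1/C$ from $\partial D_t^+$, so Cauchy estimates suffice.

For far points we use a Hardy inequality. Put $\delta=t-\tilde\rho$ and $G=\delta|Eg_1|$. Since $\delta\le C\operatorname{dist}(\cdot,\partial D_t)$, Cauchy estimates on Whitney cubes give $\|G\|_{L^2(D_t)}\le C\|g\|$. Since $\delta(z_\tau)\ge\delta(z)+\tau/C$, the Cauchy–Schwarz inequality gives
$$|Eu_1(z)|^2\le\int_0^{\tau_0}\frac{d\tau}{\delta(z_\tau)^{3/2}}\int_0^{\tau_0}\frac{G(z_\tau)^2}{\delta(z_\tau)^{1/2}}d\tau\le\frac C{\delta(z)^{1/2}}\int_0^{\tau_0}\frac{G(z_\tau)^2}{\delta(z_\tau)^{1/2}}d\tau.$$
Integrate over the far points of $D_t$, and make the volume-preserving substitution $\hat z=z_\tau$. For fixed $\hat z$, the times $\tau$ that occur lie in an interval starting at $0$, on which $\delta(R^\tau\hat z)$ is positive and decreases at rate at least $1/C$. Over that interval, $\int\delta(R^\tau\hat z)^{-1/2}d\tau\le C\delta(\hat z)^{1/2}$. The whole integral is therefore at most $C\|G\|^2$. This proves $\|Eu_1\|\le C\|g\|$.

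*(iii) Approximation of $g_2$.* Take a cutoff $\chi'$, a function of $\tilde\rho$, equal to $1$ on $D_{t+\mu/3}$ and to $0$ outside $D_{t+2\mu/3}$. Solve $\bar\partial y'=g_2\bar\partial\chi'$ on $\Omega_n(4)$ with the weight $e^{-M\tilde\rho}$. Then
$$\|y'\|_{L^2(D_t)}\le Ce^{-M\mu/6}\|g\|\le\|g\|/4$$
for a controlled $M$. The function $g_3=\chi'g_2-y'$ is holomorphic on $\Omega_n(4)$, with norm at most $C\|g\|$.

Let $c$ be the constant Laurent coefficient of $g_3$. The function $S^*1$ equals $1$ on $z_d=0$, so $g_3-S^*c$ has no constant term. The set $D_t$ lies in $\Omega_n(3)$, which is at distance at least $1/C$ from $\partial\Omega_n(4)$. By Cauchy estimates on nearby tori, a Laurent truncation of $g_3-S^*c$ of controlled degree $M'$ approximates it within $\|g\|/4$ in $L^2(D_t)$.

This truncation equals $Nu_2$ for a Laurent polynomial $u_2$. Since $T(M')$ is controlled, $\|u_2\|+\|Eu_2\|\le C\|g\|$. The pair $(u_1+u_2,\psi+c)$ solves the equation with error at most $\|g\|/2$. ∎

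### Step 4. The nonlinear equation

We apply Newton's method, starting from $(0,0)$, to
$$\mathcal F(u,\varphi):=Nu+(S^*\varphi)(1+Eu)-f\circ\Phi_u=0.$$
Step $i$ takes place on $D_t$ and $V_t$ with $t=t_n-2\eta+2^{-i}\eta$. The derivative of $\mathcal F$ is
$$(\hat u,\hat\varphi)\mapsto N\hat u+S^*\hat\varphi+\big[(S^*\varphi)E\hat u+(Eu)S^*\hat\varphi-((Ef)\circ\Phi_u)\hat u\big].$$
Suppose that $f,u,Eu,\varphi$ are bounded by $1/C$, for a large enough controlled $C$. Because Lemma 5.2 bounds $E\hat u$, the bracket is a small perturbation in the norms of that lemma. So the derivative has a right inverse with a controlled bound, uniformly in $i$.

Let $\epsilon^{(i)}$ be the sup norm of $\mathcal F$ at step $i$, so that $\epsilon^{(0)}\le\sup|f|$. By the mean value inequality, the corrections $\hat u,E\hat u,\hat\varphi$ are bounded by $C2^{di}\epsilon^{(i)}$ on the next pair of domains. The new error consists of $(S^*\hat\varphi)E\hat u$ and the second-order Taylor remainder of $f\circ\Phi_{u+\hat u}$. Hence
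$$\epsilon^{(i+1)}\le C4^{di}(\epsilon^{(i)})^2.$$
If $\sup|f|\le1/C$, the smallness assumptions persist and the iteration converges. We obtain a solution with $|u|,|\varphi|\le C\sup|f|$, on domains containing $\Omega_n(t_{n-1}+\eta)$ and $\Omega_{n-1}(t_{n-1}+\eta)$.

By (4.1), $\Phi_u$ carries $N+(S^*\varphi)E$ to $N+fE$. Its inverse on $\Omega_n(2)$ is $\Phi_v$, where $v=-u\circ\Phi_v$ is found by contraction. This proves Proposition 5.1. ∎

## 6. Necessity

Assume $\Delta<\mathfrak b(\omega)/C(d)$, with $C(d)$ large.

### 6.1. A complex vector field

Start from $f_M=0$, and apply Proposition 5.1 for $n=M,M-1,\dots,1$, setting $f_{n-1}=p_n+\varphi_n$. The bound $|f_n|\le2\varepsilon_{n+1}$ propagates, because the clusters are sparse. Let $M\to\infty$, and use Montel's theorem and a diagonal subsequence. We obtain, for all $n$, functions with
$$|f_n|\le2\varepsilon_{n+1}\ \text{ on }\Omega_n(t_n),\qquad|v_n|\le\varepsilon_{n+1}^{1/2}\ \text{ on }\Omega_n(2),$$
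such that $H_n=S_n\circ\Phi_{v_n}$ carries $N+f_nE$ to $N+f_{n-1}E$.

By (4.5), $H_n$ maps $\Omega_n(1+2^{-n})$ into $\Omega_{n-1}(1+2^{-n+1})$. So
$$G_n=H_1\circ\dots\circ H_n=\Phi_{g_n}$$
is defined on $\Omega_n(1+2^{-n})$. It carries $N+f_nE$ to $X_0:=N+f_0E$.

By Lemma 4.1(b), $H_n$ moves $\theta_d$ by at most $2\varepsilon_n$ on $P_n$, and it maps $P_n$ into $P_{n-1}$. Cauchy estimates then give $|g_n-g_{n-1}|=O(n^2\varepsilon_n)$ on $P_n$. Hence $g_n$ converges on $P$, with all its $\theta$-derivatives, to a function $g$. The $C^1$ norm of $g$ tends to $0$ as $\ell_1\to\infty$. By (4.1), $G=\Phi_g$ carries $N$ to $X_0$ on $P$.

### 6.2. The conjugacy does not extend

Let $z(\xi)=(1,\dots,1,e^\xi)$, and define $\xi_n>0$ by $\rho_n(z(\xi_n))=1$. Then $\xi_0>10d\Delta$, the sequence $\xi_n$ decreases to a limit $\xi_\infty$, and $S_n(z(\xi_n))=z(\xi_{n-1})$.

**Lemma 6.1.** We have $\xi_\infty\le\Delta/4$. If $\mathfrak b(\omega)=\infty$, then $\xi_\infty=0$.

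*Proof.* Let $K_n$ be the closure of the set of $x$-coordinates of the points of $\Omega_n(4)$ with $x_d\ge-C_2\Delta$. These are nested compact convex sets in a ball of radius $O_d(\Delta)$. For our vectors $k$ we have $h_{K_n}(k)=h_n(k)$, because the discarded points have $k\cdot x\le0$. By Lemma 4.1(a), $h_n(k)\le c_k$ for $k\in\Gamma_n$.

Suppose that for all large $n$ and all $k\in\Gamma_n$, the maximum in (4.3) equals its first entry. Then the sets $2K_n$ satisfy (3.1), so $\mathfrak w(\Gamma)=O_d(\Delta)$. This contradicts property 3 of Lemma 3.1.

So the second entry is attained for infinitely many $n$. For such $n$ and $k$, Lemma 4.1(a) gives
$$\xi_n<c_k/k_d\le h_P(k)/k_d+4d\Delta/n.$$
Now use (4.2). The quantity there tends to $0$ when the directions converge to $\nu$. ∎

Let $\Theta_n(z_d)$ and $\Theta(z_d)$ be the last coordinates of $G_n(1,\dots,1,z_d)$ and $G(1,\dots,1,z_d)$. The function $\Theta$ is defined on the closed unit disc.

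**Lemma 6.2.** If $\Delta'>\xi_\infty$, then $\Theta$ has no holomorphic extension to $|z_d|<e^{\Delta'}$ that is bounded by $e^{2\Delta}$.

*Proof.* The map $S_1\circ\dots\circ S_i$ sends $\Omega_i(4)$ into the bounded set $\Omega_0(4)$. Its derivative on $\Omega_i(3)$ is therefore controlled at stage $i$. Remove the maps $\Phi_{v_1},\dots,\Phi_{v_n}$ from $G_n$ one at a time, in this order. The $i$-th removal changes the value by at most $\varepsilon_{i+1}^{1/4}$. Hence
$$|\Theta_n(e^{\xi_n})-e^{\xi_0}|\le\varepsilon_1.$$

The functions $\Theta_n$ are holomorphic and uniformly bounded on discs $|z_d|\le e^{\xi_n+\eta_n}$, where $1/\eta_n\ge n$ is controlled. On the unit circle, $|\Theta-\Theta_n|=O(n^2\varepsilon_{n+1})$. Also $\eta_n\ell_{n+1}^{1/3}\to\infty$.

If the extension existed, the three-circles theorem would give $\Theta(e^{\xi_n})-\Theta_n(e^{\xi_n})\to0$. Then $|\Theta(e^{\xi_\infty})|\ge e^{10d\Delta}-\varepsilon_1>e^{2\Delta}$, a contradiction. ∎

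### 6.3. A real vector field

We weld the part of $X_0$ outside $G(P)$ to its mirror image. Use the coordinates $\theta'\in\mathbb C^{d-1}$, with $|\operatorname{Im}\theta'|<2\Delta$, and $\zeta=\nu\cdot\theta/\nu_d\in\mathbb C/2\pi\mathbb Z$. The deck transformations are real translations. The region $P$ becomes $\operatorname{Im}\zeta\ge0$, and $G$ acts on each fibre by $G_{\theta'}(\zeta)=\zeta-ig$.

Extend $g$ to $\operatorname{Im}\zeta<0$ by Seeley's linear extension operator [S] in the variable $\operatorname{Im}\zeta$, cut off so as to vanish for $\operatorname{Im}\zeta\le-1$. The extension is smooth, $C^1$-small, holomorphic in $\theta'$, and invariant under deck transformations. Each $G_{\theta'}$ is now a diffeomorphism of the cylinder. Its Beltrami coefficient $\mu_{\theta'}$ is small, smooth, and supported in $-1\le\operatorname{Im}\zeta\le0$.

Let $W_{\theta'}$ be the quasiconformal self-map of the cylinder with Beltrami coefficient
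$$\mu_{\theta'}(\zeta)+\overline{\mu_{\bar\theta'}(\bar\zeta)},$$
normalized so that $W_{\theta'}(\zeta)-\zeta$ has opposite limits at the two ends. By the Ahlfors–Bers theorem [AB] and elliptic regularity, $W(\theta',\zeta)=(\theta',W_{\theta'}(\zeta))$ is a smooth diffeomorphism, holomorphic in $\theta'$ and uniformly close to the identity. By uniqueness, it commutes with the deck transformations and with complex conjugation.

On $\operatorname{Im}\zeta<0$, the maps $W$ and $G$ have the same Beltrami coefficient, and both are holomorphic in $\theta'$. By the chain rule, $\Psi=W\circ G^{-1}$ is holomorphic in all variables on $G(\{\operatorname{Im}\zeta<0\})$.

Define $X=\Psi_*X_0$ below the hypersurface $W(\{\operatorname{Im}\zeta=0\})$, and $X(\theta)=\overline{X(\bar\theta)}$ above it. Since $\Omega_0(2)$ contains the box of §4, this defines $X$ for $|\operatorname{Im}\zeta|<6d\Delta$. On the hypersurface both definitions equal $W_*N$. By Morera's theorem, $X$ is holomorphic.

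Cauchy estimates for $\Psi-\mathrm{id}$ show that $X-\omega$ is small where $|\operatorname{Im}\zeta|=5d\Delta$ and $|\operatorname{Im}\theta'|\le3\Delta/2$. By the maximum principle in $\zeta$, it is small on $\mathbb T_{3\Delta/2}$, and it tends to $0$ there as $\ell_1\to\infty$. The field $X$ is real on $\mathbb T^d$, where $W$ is a smooth conjugacy from $\omega$ to $X$. Any other conjugacy is $W$ composed with a translation.

**Proof of Theorem A(b) and (c).** Suppose $W|_{\mathbb T^d}$ extends to a holomorphic map $\tilde W:\mathbb T_{\Delta'}\to\mathbb T_\Delta$ with $\Delta'>\xi_\infty$. Then $\tilde W$ still carries $\omega$ to $X$.

No non-real point has a real image under $\tilde W$. Otherwise, by density of orbits, a whole torus $\{\operatorname{Im}\theta=y\}$ with $y\ne0$ would have a real image. But $\operatorname{Im}(\tilde W-\mathrm{id})$ has mean zero on that torus.

So on the fibre $\theta'=0$, the map $\tilde W$ sends $\{-\Delta'<\operatorname{Im}\zeta<0\}$ into $\{-\Delta<\operatorname{Im}\zeta<0\}$. On that strip $\Psi^{-1}\circ\tilde W$ is holomorphic, and its boundary values on the real circle are those of $G$. It extends $\Theta$ to $|z_d|<e^{\Delta'}$, with the bound $e^{2\Delta}$. This contradicts Lemma 6.2.

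By Lemma 6.1 we may take $\Delta'=\Delta/2$, which proves (b). If $\mathfrak b=\infty$, we may take any $\Delta'>0$, which proves (c).

If $\omega=(1,\alpha)$, the first component of $X$ equals $1$. The return map to $\{\theta_1=0\}$ is close to the translation on the strip of width $\Delta$, and it is linearized by the restriction of $W$. This section contains the fibre $\theta'=0$, so the same argument applies. ∎

**Second part of Theorem B.** We use Mañé's Hamiltonian $H=X(\theta)\cdot I+|I|^2/2$; compare [Bo]. Its zero section is invariant and carries the flow $X$. It suffices to show that there is no other invariant Lagrangian graph with rotation vector $\omega$.

The cotangent lift of $W$ turns $H$ into $\omega\cdot I+Q(\theta,I)$, where $Q$ is a positive definite quadratic form in $I$. On an invariant graph $I=c+dv(\theta)$, the Hamiltonian has a constant value $h_0$. Integration over the torus gives $h_0=c\cdot\omega+\int Q$. Averaging $I\cdot\dot\theta=h_0+Q$ along an orbit with rotation vector $\omega$ gives $c\cdot\omega\ge h_0$. Hence $Q=0$ on the graph, so it is the zero section. ∎

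## 7. Non-Brjuno vectors with $\mathfrak b=0$

We finish the proof of Theorem C. As in [AC], we let the direction of the resonances rotate. Let $m\ge2$, $d=m+1$, and let $\beta_n$ be $\tfrac14$ plus the fractional part of $n\sqrt2$.

We construct $\omega=(1,\alpha)$ and rapidly growing vectors $k_n=(p_n,q_n)\in\mathbb Z\times\mathbb Z_{\ge0}^m$. Each $q_n$ is primitive, and $u_n=q_n/|q_n|$ is within $n^{-2}$ of $(\cos\beta_n,\sin\beta_n,0,\dots,0)$. We require, for a small $c>0$,
$$\big|w(k_n)-|q_n|/n\big|\le1,\qquad|k\cdot\omega|\ge c\,e^{-|k|^{1/2}}\quad\text{for }k\notin\textstyle\bigcup_n\mathbb Zk_n.\tag{7.1}$$

*Construction.* Start from a vector $\alpha_0\in(0,1)^m$ that is Diophantine with exponent $d$. Suppose $\alpha_{n-1}$ is Diophantine with exponent $d$ and satisfies (7.1) for $k_1,\dots,k_{n-1}$. We assume strict inequalities in the first condition, and the constant $c(1+2^{1-n})$ in the second.

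Choose $q_n$ of very large length $q$, and $p_n$ with $|k_n\cdot(1,\alpha_{n-1})|\le1$. Within $O(1/q)$ of $\alpha_{n-1}$, take a box with sides $1/q$ along $q_n^\perp$. Its extent along $q_n$ is given by $k_n\cdot\omega>0$ and $|w(k_n)-q/n|<1$. We check the second condition on this box, with the constant $c(1+2^{-n})$, for $k=(p,\hat k)$.

- If $|k|\le q^{1/(d+2)}$, the relative change in $k\cdot\omega$ tends to $0$ as $q\to\infty$. So the inequalities for these $k$ persist, as does the first condition for $k_1,\dots,k_{n-1}$.
- If $k$ is longer and $\hat k$ is not parallel to $q_n$, the component of $\hat k$ along $q_n^\perp$ has length at least $1/q$. The condition fails on a proportion $O(q^2e^{-|k|^{1/2}})$ of the box.
- If $\hat k=lq_n$ and $k\ne lk_n$, failure requires $|l|\ge e^{q/n}/6$. It occurs on a proportion $O(e^{q/n}e^{-|k|^{1/2}})$ of the box.

The sum of these proportions tends to $0$ as $q\to\infty$. So the box contains a suitable Diophantine $\alpha_n$. The limit $\alpha$ satisfies (7.1).

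Since $\sum w(k_n)/|q_n|=\infty$ and the $q_n$ are lacunary, (1.1) fails. The $q_n$ have nonnegative entries. So the divisors $e^{2\pi iq_n\cdot\alpha}-1$ also occur in Brjuno's condition for germs, and that condition fails too.

*Proof that $\mathfrak b(\omega)=0$.* Put $x_n=n^{-1/4}u_n$. For large $n$ and all $l\ge1$,
$$(x_n\pm x_{n+l})\cdot u_n\ge c'n^{-11/12}\ge3/n.$$
The plus sign is clear. For the minus sign and $l\ge n^{1/3}$, use the difference of the lengths. For $l<n^{1/3}$, use that the angle between $u_n$ and $u_{n+l}$ is at least $1/(4l)$.

Let $A_n\subset\{0\}\times\mathbb R^m$ be the closed convex hull of $\{\pm x_i:i\ge n\}$. These sets shrink to $0$. On each nonzero multiple of $k_n$, the support function drops by at least $3|q_n|/n\ge w(k_n)$ from $A_n$ to $A_{n+1}$.

Pass from $A_n$ to $A_{n+1}$ by linear Minkowski interpolation, using the integer times $t\in(w(k_{n-1}),w(k_n)]$. At each of these times the drop on nonzero multiples of $k_n$ is at least $1$. By (7.1) and the rapid growth of the $k_i$, every other $k$ with $w(k)\ge t$ satisfies $|k|\ge t^2/4$ once $t$ is large. Adding balls of radius $4\sum_{l\ge t}l^{-2}$ therefore gives (1.2), with sets shrinking to a point. ∎
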